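\documentclass[11pt]{article}
\usepackage{algorithm,algorithmic,enumitem,amsthm,amsfonts,amsmath,geometry}

\title{A Simple $O(n^{\varepsilon})$-Space Algorithm for the\\ Grid Graph Reachability Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\eps}{\varepsilon}
\newcommand{\tldO}{\widetilde{O}}
\newcommand{\Sweep}{\mathsf{Sweep}}
\newcommand{\Cut}{\mathsf{Cut}}
\newcommand{\Close}{\mathsf{Close}}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}
\maketitle

\begin{abstract}
In the grid graph reachability problem we are given a directed graph on the $n$ points of a grid, with edges only between neighboring points, and we ask whether one given vertex can reach another.
Ashida and Nakagawa solved it in polynomial time and $\tldO(n^{1/3})$ space,\footnote{Space is counted in bits, and $\tldO(f(n))$ stands for $O(f(n)\log n)$. All algorithms are deterministic.} and Jain and Tewari lowered the space to $O(n^{1/4+\eps})$.
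We give a short proof of the theorem of Ashida and Nakagawa whose only outside ingredient is the classical separator theorem of Lipton and Tarjan.
The same proof gives polynomial time and $O(n^{\eps})$ space for every fixed $\eps>0$.
By a known reduction, this bound extends to all directed planar graphs.
\end{abstract}

\section{Introduction}

Deciding whether a directed graph has a path from a vertex $s$ to a vertex $t$ is the standard NL-complete problem.
Breadth first search solves it quickly in about linear space, while Savitch's algorithm \cite{savitch} needs only $O(\log^2 n)$ space but takes superpolynomial time.
Wigderson \cite{wigderson} asked whether polynomial time can be combined with $O(n^{1-\delta})$ space for some $\delta>0$.
For general graphs, the smallest space known to suffice in polynomial time is $n/2^{\Theta(\sqrt{\log n})}$, due to Barnes, Buss, Ruzzo and Schieber \cite{bbrs}.

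Planarity helps; all the following bounds are for polynomial-time algorithms.
Space $O(n^{1/2+\eps})$ was obtained for grid graphs by Asano and Doerr \cite{asano-doerr} and for planar graphs by Imai et al.\ \cite{imai}.
Asano et al.\ \cite{aknw} improved the latter to $\tldO(\sqrt n)$, and Chakraborty and Tewari \cite{layered} reached $O(n^\eps)$ for layered planar graphs.
Ashida and Nakagawa \cite{ashida} proved that $\tldO(n^{1/3})$ space suffices for grid graphs.
They replace subgrids by planar gadgets with labeled edges, verify the gadgets by a long case analysis, and adapt the algorithm of \cite{aknw} to the labels.
Jain and Tewari \cite{jain} then obtained $O(n^{1/4+\eps})$, and their work is the closest to ours.
They replace paths through subgrids by edges, keep a maximal noncrossing set of these edges, triangulate it, run the small-space separator algorithm of \cite{imai}, and add shield edges to the result to form a ``pseudoseparator''.

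In this paper we reprove the theorem of Ashida and Nakagawa without gadgets, without any analysis of how edges cross, and without any earlier small-space algorithm for separators or reachability.
The proof gives $O(n^\eps)$ space for every $\eps>0$, which to our knowledge is new.

Several ingredients are borrowed.
Selecting a maximal noncrossing family of paths and separating the resulting planar graph is the idea of Jain and Tewari.
Describing reachability along a directed path by a single position is familiar from Thorup's oracle \cite{thorup}, and related devices appear in \cite{ashida,jain}.
Grouping vertices into connected clusters before looking for a separator is done in \cite{gazit,imai}.
We eliminate vertices as in Warshall's algorithm \cite{warshall}, and we treat components before their separator as in nested dissection \cite{lrt}.
What we add is a way to restore planarity after \emph{any} elimination, which lets us recurse on the separator as well as on the components.
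A large separator therefore never has to be stored vertex by vertex, and the following theorem is applied only to graphs that fit in memory.

\begin{theorem}[Lipton and Tarjan \cite{lt79}]\label{thm:lt}
Given an undirected planar graph with $m$ vertices, one can find in polynomial time a set of at most $\sqrt{8m}$ vertices whose removal leaves no component with more than $2m/3$ vertices.
\end{theorem}

\section{Preliminaries and an Outline of the Algorithm}

The input is a \emph{grid graph} $G=(V,E)$ with two distinct vertices $s$ and $t$.
Thus $V$ consists of the $n$ points of a rectangular grid, and each directed edge joins two horizontal or vertical neighbors.
Let $\Lambda$ be the undirected planar graph on $V$ in which \emph{all} such neighbors are adjacent.

A \emph{walk} is a sequence $P=(v_0,\dots,v_\ell)$ of vertices, $\ell\ge0$, with $(v_{i-1},v_i)\in E$ for $1\le i\le\ell$.
Vertices may repeat.
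The \emph{ends} of $P$ are its \emph{tail} $v_0$ and its \emph{head} $v_\ell$, and its \emph{interior} is the set $I(P)=\{v_1,\dots,v_{\ell-1}\}$.

Fix a positive integer constant $d$ and put $q=\lceil n^{1/d}\rceil$.
Number the vertices $0,\dots,n-1$ row by row, reversing direction in every other row, so that consecutive vertices are adjacent in $\Lambda$.
For $0\le j\le d$, partition the vertices $i$ according to the value of $\lfloor i/q^j\rfloor$, and call the parts \emph{$j$-blocks}.
Every block is connected in $\Lambda$.
A $0$-block is a single vertex, $V$ is the only $d$-block, and for $j\ge1$ a $j$-block is the union of at most $q$ $(j-1)$-blocks.

\medskip\noindent
\underline{Computational Model}

\medskip\noindent
We use Turing machines with read-only input and write-only output, and charge only for the work tapes.
Every subroutine receives $G$ as part of its input, and $L\ge n$ denotes the length of that input.

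We compose subroutines in the usual way.
To run $B$ on the output of $A$, we keep the position of $B$'s input head, and restart $A$ whenever $B$ needs a symbol.
If $A$ and $B$ take polynomial time, so does their composition, and its space is the sum of theirs plus $O(\log L)$.
So an algorithm with a constant number of stages may pass polynomially long data from stage to stage without storing them.

\medskip\noindent
\underline{Outline of the Algorithm}

\medskip\noindent
We work with a graph whose edges stand for walks of $G$.
To \emph{eliminate} a vertex set $X$ is to provide a direct edge for every route whose intermediate stops lie in $X$.
Eliminating $V$ solves the problem.
We eliminate a union $X$ of $O(q^2)$ $j$-blocks as follows.
\begin{enumerate}
\item Split $X$ into $O(q^3)$ $(j-1)$-blocks.
Greedily select internally disjoint walks between them, and cut all walks where they meet the interior of a selected one.
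The remaining connections between the blocks form a planar graph.
\item Remove $O(q^2)$ blocks from this graph so that each component has $O(q^2)$ blocks.
Recursively eliminate each component, and then recursively eliminate the removed blocks.
\item Repair the cuts by eliminating the interiors of the selected walks.
This takes one counter per selected walk.
\end{enumerate}
The recursion has constant depth $d$, and each call stores $q^{O(1)}$ words.
This leads to our main theorem, whose case $\eps=1/3$ contains the main theorem of \cite{ashida}.

\begin{theorem}\label{thm:main}
For every fixed $\eps>0$, reachability in $n$-vertex grid graphs can be decided in polynomial time and $O(n^\eps)$ space.
\end{theorem}

\section{Graph Transformations}

This section makes elimination precise and gives the subroutines for steps 3 and 1.

\subsection{Walk Graph}

A \emph{walk graph} $H$ is a list of walks of $G$, each with at least one edge and each written out in full.
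We call these walks the \emph{links} of $H$, and write $I(H)$ for the union of their interiors.
A \emph{chain} of $H$ from $u$ to $v$ is a sequence of links $P_1,\dots,P_m$, $m\ge1$, such that $P_1$ has tail $u$, $P_m$ has head $v$, and the head of $P_i$ is the tail of $P_{i+1}$ for $i<m$.
The heads of $P_1,\dots,P_{m-1}$ are its \emph{junctions}.
It is an \emph{$X$-chain} if all its junctions lie in $X$; the vertices $u$ and $v$ may lie anywhere.

\begin{definition}
Let $X\subseteq V$. A walk graph $H'$ is an \emph{$X$-closure} of a walk graph $H$ if
\begin{enumerate}[label={\rm(C\arabic*)},leftmargin=*]
\item whenever $H$ has an $X$-chain from $u$ to $v$, there is a link of $H'$ from $u$ to $v$, and
\item $I(H')\subseteq I(H)\cup X$.
\end{enumerate}
\end{definition}

A closure may join more pairs than (C1) asks for.
This does no harm, since every link is a walk of $G$.

\begin{lemma}\label{lem:compose}
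If $H'$ is an $X$-closure of $H$ and $H''$ is a $Y$-closure of $H'$, then $H''$ is an $(X\cup Y)$-closure of $H$.
\end{lemma}

\begin{proof}
Break an $(X\cup Y)$-chain of $H$ at its junctions in $Y$.
Each part is an $X$-chain, so it can be replaced by a link of $H'$.
These links form a $Y$-chain of $H'$, which can be replaced by a link of $H''$.
Also, $I(H'')\subseteq I(H')\cup Y\subseteq I(H)\cup X\cup Y$.
\end{proof}

The vertices of a few walks are easy to eliminate, however long the walks are.

\begin{lemma}\label{lem:sweep}
There is an algorithm $\Sweep$ that, given a walk graph $H$ and walks $Q_1,\dots,Q_h$, outputs a $Z$-closure of $H$, where $Z$ is the set of vertices on $Q_1,\dots,Q_h$.
It uses polynomial time and $O((h+1)\log L)$ space.
\end{lemma}

\begin{proof}
We treat each $v\in V$ in turn and search backwards from it.
We store the length of one prefix of each $Q_i$, initially empty.
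Let $R$ consist of $v$ and the vertices on these prefixes.
Repeat the following round as long as possible.
\begin{quote}
Take the first link $P$ of $H$ whose head is in $R$ and whose tail $z$ is in $Z\setminus R$.
Take the first $Q_i$ containing $z$, and extend its prefix up to and including the first occurrence of $z$.
\end{quote}
Each round enlarges $R$, so there are at most $n$ rounds.
If a vertex $x$ enters $R$ in this round, let $W(x)$ be the walk that follows $Q_i$ from the first occurrence of $x$ to that of $z$, and then follows $P$.
The head of $W(x)$ was in $R$ before the round, and all its earlier vertices lie in $Z\cup I(H)$.
We do not store $W(x)$.
When we need it, we repeat the search with a second set of counters until $x$ enters $R$.

When the search ends, we output one walk for each link $P$ of $H$ with head in $R$: print $P$, and while the last printed vertex $x$ is not $v$, continue along $W(x)$.
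Each continuation ends at a vertex that entered $R$ earlier, so we reach $v$ after at most $n$ of them.
The interior of the printed walk lies in $Z\cup I(H)$, which gives (C2).

For (C1), let $P_1,\dots,P_m$ be a $Z$-chain from $u$ to $v$, and consider the final set $R$.
The head of $P_m$ is in $R$.
If $i>1$ and the head of $P_i$ is in $R$, then so is its tail, because this tail lies in $Z$ and no further round is possible.
By induction the head of $P_1$ is in $R$, so we print a walk from $u$ to $v$.

The time is polynomial, and we store $2h+O(1)$ counters and pointers.
\end{proof}

\subsection{Block Graph}

Links may intersect, so the pairs of blocks joined by links need not form a planar graph.
The next lemma restores planarity by cutting the links along a few walks.

\begin{lemma}\label{lem:cut}
There is an algorithm $\Cut$ with the following behavior.
Its input is a walk graph $H$ and at most $r$ disjoint blocks, $r\ge1$, whose union $X$ satisfies $I(H)\cap X=\emptyset$.
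In polynomial time and $O(r\log L)$ space, it outputs a simple undirected planar graph $\Gamma$ whose vertices are these blocks, walks $Q_1,\dots,Q_h$ with $h\le3r$, and a walk graph $H_0$.
If $Z$ is the set of vertices on $Q_1,\dots,Q_h$, then
\begin{enumerate}[label={\rm(\alph*)}]
\item $I(H_0)\cup Z\subseteq I(H)$;
\item if $H$ has an $X$-chain from $u$ to $v$, then $H_0$ has an $(X\cup Z)$-chain from $u$ to $v$;
\item if both ends of a link of $H_0$ lie in $X$, then their blocks are equal or adjacent in $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with no edges in $\Gamma$ and scan the links of $H$.
\emph{Select} a link if its ends lie in two distinct given blocks that are not yet adjacent, and its interior is disjoint from the interiors of all links selected so far.
When a link is selected, make its two blocks adjacent.

Each selected link contains a path of $\Lambda$ between its ends.
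The interiors of these paths avoid one another, and they avoid the blocks because $I(H)\cap X=\emptyset$.
The blocks are disjoint and connected in $\Lambda$.
Contracting each block to a vertex and each path to an edge shows that $\Gamma$ is a minor of $\Lambda$.
Hence $\Gamma$ is planar, and by Euler's formula at most $3r$ links are selected.

Let $Q_1,\dots,Q_h$ be the selected links with their first and last vertices deleted, omitting any that become empty.
Thus $Z$ is the union of the interiors of the selected links.
Cut every link of $H$ at each interior occurrence of a vertex of $Z$, so that this vertex ends one piece and starts the next.
Let $H_0$ consist of all the pieces, including the links that were not cut.
Then (a) is clear, and (b) holds because each link of $H$ has become a $Z$-chain of $H_0$.

For (c), let $P$ be a link of $H_0$ with both ends in $X$.
Since $Z\cap X=\emptyset$, neither end was created by a cut.
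So $P$ is an uncut link of $H$, which means $I(P)\cap Z=\emptyset$.
In particular, $P$ met the disjointness condition when it was scanned.
If its ends lie in distinct blocks, then either these were already adjacent, or $P$ was selected and made them adjacent.

We store only $\Gamma$ and a pointer to each selected link.
The disjointness tests and the cutting are done by scanning the input with $O(1)$ further pointers.
\end{proof}

\section{Apply the Separator Theorem to a Block Graph}

We use the following standard consequence of Theorem~\ref{thm:lt} (see \cite{lt80}).

\begin{lemma}\label{lem:sep}
Given a planar graph with at most $r$ vertices, one can find in time polynomial in $r$ a set of at most $16r^{2/3}$ vertices whose removal leaves no component with more than $r^{2/3}$ vertices.
\end{lemma}

\begin{proof}
While some component has $m>r^{2/3}$ vertices, remove from it the set given by Theorem~\ref{thm:lt}, and charge $\sqrt{8/m}$ to each of its $m$ vertices.
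The total charge bounds the number of removed vertices.
The successive values of $m$ for which a fixed vertex is charged all exceed $r^{2/3}$, and each is at most $2/3$ of the previous one.
So this vertex pays at most $\sqrt8\,r^{-1/3}\sum_{i\ge0}(2/3)^{i/2}<16r^{-1/3}$.
\end{proof}

From now on put
\[
k=16^3q^2 \quad\text{and}\quad r=kq=(16q)^3, \qquad\text{so that}\qquad 16r^{2/3}=k.
\]
If we split $k$ blocks into at most $r$ smaller ones and apply Lemma~\ref{lem:sep}, then the separator and every component again have at most $k$ blocks.
Algorithm~\ref{alg:close} recurses on all of them.

\begin{algorithm}[ht]
\caption{$\Close_j(H,X)$}\label{alg:close}
\begin{algorithmic}[1]
\REQUIRE A walk graph $H$ and a union $X$ of at most $k$ $j$-blocks, with $I(H)\cap X=\emptyset$.
\ENSURE Output an $X$-closure of $H$.
\STATE if $j=0$, return the output of $\Sweep$ on $H$ and the one-vertex walks $(x)$, $x\in X$
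\STATE run $\Cut$ on $H$ and the at most $r$ $(j-1)$-blocks in $X$, obtaining $\Gamma$, $Q_1,\dots,Q_h$ and $H_0$
\STATE apply Lemma~\ref{lem:sep} to $\Gamma$; let $S$ be the union of the removed blocks, and let $C_i$ be the union of the blocks in the $i$th remaining component
\STATE $H_1\leftarrow H_0\cup\bigcup_i\Close_{j-1}(H_0,C_i)$
\STATE $H_2\leftarrow\Close_{j-1}(H_1,S)$
\STATE return $H_3=\Sweep(H_2;Q_1,\dots,Q_h)$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:correct}
On every input that meets its requirement, $\Close_j(H,X)$ outputs an $X$-closure of $H$.
\end{lemma}

\begin{proof}
We use induction on $j$. The case $j=0$ is Lemma~\ref{lem:sweep}.
Let $j\ge1$, put $C=\bigcup_iC_i=X\setminus S$, and let $Z$ and (a)--(c) be as in Lemma~\ref{lem:cut}.
The set $S$ and each set $C_i$ are unions of at most $k$ $(j-1)$-blocks.

By (a), $I(H_0)$ avoids $X$, so the calls in line 4 meet the requirement.
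We claim that $H_1$ is a $C$-closure of $H_0$.
Condition (C2) follows from (C2) for the individual calls.
For (C1), take a $C$-chain of $H_0$.
If it has no junction, it is a single link of $H_0\subseteq H_1$.
Otherwise, any two consecutive junctions lie in $C$ and are the ends of a link of $H_0$, so by (c) they lie in the same $C_i$.
The chain is therefore a $C_i$-chain for a single $i$, and $\Close_{j-1}(H_0,C_i)$ supplies the required link.
This proves the claim.

Now $I(H_1)\subseteq I(H_0)\cup C$ avoids $S$, so the call in line 5 meets the requirement too, and $H_2$ is an $S$-closure of $H_1$.
By Lemma~\ref{lem:sweep}, $H_3$ is a $Z$-closure of $H_2$.
Applying Lemma~\ref{lem:compose} twice, we see that $H_3$ is an $(X\cup Z)$-closure of $H_0$.
Together with (b), this gives (C1) for $H$ and $X$.
Together with (a), it gives $I(H_3)\subseteq I(H_0)\cup X\cup Z\subseteq I(H)\cup X$, which is (C2).
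\end{proof}

\begin{lemma}\label{lem:cost}
There is an absolute constant $a$ such that, for every fixed $d$ and every $j\le d$, $\Close_j$ runs in time polynomial in $L$ and in $O(q^a\log L)$ space.
The polynomial and the implied constant may depend on $d$.
\end{lemma}

\begin{proof}
Line 3 works on a graph with at most $r=O(q^3)$ vertices, which we copy to the work tape and process in time polynomial in $r$.
It therefore takes $O(q^a\log L)$ space for some absolute constant $a\ge3$.

Call an algorithm \emph{cheap} if it takes polynomial time and $O(q^a\log L)$ space.
Line 3 is cheap, and so are the calls to $\Sweep$ and $\Cut$, by Lemmas~\ref{lem:sweep} and~\ref{lem:cut}.
In particular $\Close_0$ is cheap.
The composition of two cheap algorithms is cheap, because the intermediate output has length $L^{O(1)}$, whose logarithm is $O(\log L)$.

Suppose that $\Close_{j-1}$ is cheap.
Then so is line 5.
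So is line 4, since its at most $r$ calls do not depend on one another: we run them in turn in the same space and concatenate their outputs.
Regard lines 2--6 as five stages, each of which also copies its input to its output for use by later stages.
Then $\Close_j$ is a composition of five cheap algorithms, and is cheap.
Since $d$ is a constant, this step is repeated only a constant number of times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $d>a/\eps$.
Let $H$ be the list of the edges of $G$, viewed as walks.
Then $I(H)=\emptyset$ and $V$ is a single $d$-block, so by Lemma~\ref{lem:correct} the call $\Close_d(H,V)$ outputs a $V$-closure $H'$ of $H$.
We accept if and only if $H'$ has a link from $s$ to $t$.
Such a link is a walk of $G$, so it shows that $t$ is reachable from $s$.
Conversely, a path from $s$ to $t$ is a $V$-chain of $H$, so by (C1) it yields such a link.
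By Lemma~\ref{lem:cost}, the time is polynomial and the space is $O(n^{a/d}\log n)=O(n^\eps)$.
\end{proof}

Since $\eps$ is arbitrary, the theorem survives a polynomial increase in the size of the graph.

\begin{corollary}
For every fixed $\eps>0$, reachability in $n$-vertex directed planar graphs can be decided in polynomial time and $O(n^\eps)$ space.
\end{corollary}

\begin{proof}
Allender et al.\ \cite{allender} give a log-space reduction from directed planar reachability to grid graph reachability.
The resulting grids have at most $n^c$ points for some constant $c$.
Compose this reduction with the algorithm of Theorem~\ref{thm:main} for the exponent $\eps/c$.
\end{proof}

\section{Conclusion}

A greedy choice of disjoint walks, a search with one counter per walk, and the planar separator theorem are enough to decide grid graph reachability in polynomial time and $O(n^\eps)$ space, and in particular in $\tldO(n^{1/3})$ space.
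We made no attempt to optimize the running time.
Each level of the recursion feeds the output of one recursive stage into another, so the degree of the polynomial is large already for $\eps=1/3$ and grows rapidly with $1/\eps$.
The method therefore leaves open whether polylogarithmic space and polynomial time can be achieved together.
It also does not answer Wigderson's question for general graphs, where the block graph need not have a small separator.

\end{document}
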